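\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.09in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ran}{ran}
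\DeclareMathOperator{\gr}{gr}

\title{One can hear the shape of a generic analytic convex body in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, two generic strictly convex real analytic domains with the same Dirichlet spectrum are congruent. Neither symmetry nor closeness to a model domain is required. The exceptional set is meagre and has measure zero.

The result follows from a local theorem: generically, the wave invariants of a single bouncing ball orbit determine the full Taylor series of the boundary at both of its endpoints. We also deduce that, in odd dimensions, a generic pair of strictly convex analytic obstacles is determined by its resonances among all such pairs.
\end{abstract}

\maketitle

\section{Introduction}

A closed connected analytic hypersurface is determined by its Taylor series at one point. The singularities that a periodic billiard orbit produces in the wave trace are computed from the Taylor series of the boundary at its vertices. One therefore expects Kac's question to have a positive answer for generic analytic domains, and this conjecture is the motivation of \cite{Ze09}. Zelditch proved it there for plane domains with a mirror symmetry. Hezari and Zelditch \cite{HZ10} proved it for domains in $\R^n$ with all $n$ mirror symmetries of an ellipsoid, and raised the problem of removing these symmetries. Their later theorem \cite{HZ22} needs no symmetry of the competing domain, but it concerns only nearly circular ellipses. Here we remove all symmetry assumptions, in all dimensions.

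\begin{theo}\label{main}
Let $n\ge2$. Two generic strictly convex analytic domains in $\R^n$ with the same Dirichlet spectrum are congruent.

More precisely, let $\Omega$ be generic. Then $\Omega$ has a simple bouncing ball orbit, and every bounded analytic domain $\Omega'$, convex or not, which is isospectral to $\Omega$ and has a simple bouncing ball orbit is congruent to $\Omega$.
\end{theo}

We now define the terms. Fix $\delta>0$ and let $\mathfrak B$ be the Banach space of real analytic functions on $S^{n-1}$ obtained by completing the real polynomials in the supremum norm over $\{z\in\C^n: z\cdot z=1,\ |\operatorname{Im}z|\le\delta\}$. Let $\cU\subset\mathfrak B$ be the open set of positive functions $\rho$ whose radial graph has positive principal curvatures. We identify $\rho$ with the domain that this graph bounds.

\begin{defi}\label{generic}
A subset of $\cU$ is \emph{negligible} if it lies in a countable union of closed sets, each of which meets every translate of some finite dimensional space of polynomials in a Lebesgue null set. \emph{Generic} means outside a certain negligible set, specified in Proposition \ref{genprop}.
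\end{defi}

Negligible sets are meagre. By Fubini's theorem they also have probability zero for any random series of spherical harmonics in $\mathfrak B$ with independent, absolutely continuous coefficients.

A \emph{periodic orbit} is a closed billiard trajectory that meets the boundary only transversally. A \emph{closed trajectory} may also touch the boundary or glide along it. The lengths of closed trajectories form the length spectrum. We write $P_\gamma$ for the linearized Poincar\'e map. Near each vertex we write the boundary as a graph $x_n=f(x)$ over its tangent plane, with the $x_n$-axis pointing inward. By the law of reflection the normal is algebraic over the field generated by the coordinates of the vertices, and we choose the whole orthonormal frame to be algebraic over this field.

\begin{defi}\label{orbits}
Let $\gamma$ be a primitive periodic orbit of length $L$.
\begin{enumerate}
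\item $\gamma$ is \emph{self-retracing} if it runs back and forth along a polygonal path that is normal to the boundary at both ends. It is a \emph{bouncing ball orbit} if this path is a segment.
\item $\gamma$ is \emph{nondegenerate} if no eigenvalue of $P_\gamma$ is a root of unity.
\item $\gamma$ is \emph{simple} if it is nondegenerate and, for every $r\ge1$, the number $rL$ is isolated in the length spectrum and is the length of no closed trajectory other than $\gamma^r$ and its reverse.
\item $\gamma$ is \emph{transcendental} if the coordinates of its distinct vertices, together with all Taylor coefficients of order $\ge2$ of the boundary at these points, are algebraically independent over $\Q$.
\end{enumerate}
\end{defi}

Most of the work goes into the following local statement about the wave trace $w_\Omega(t)=\Tr\cos t\sqrt{-\Delta_\Omega}$.

\begin{theo}\label{local}
Let $\Omega,\Omega'\subset\R^n$ be smooth domains. Let $\gamma$ be a transcendental self-retracing orbit of $\Omega$, and let $\gamma'$ be a nondegenerate bouncing ball orbit of $\Omega'$. Suppose that for every $r\ge1$ the orbits $\gamma^r$ and $\gamma'^{\,r}$ contribute the same singularity to the two wave traces. Then $\gamma$ is a bouncing ball orbit. Moreover, after a rigid motion, $\gamma=\gamma'$ and the two boundaries have the same Taylor series at both endpoints.
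\end{theo}

We describe the proof. The singularities determine the quantum Birkhoff normal form $F$ of $\gamma$. This is a power series in $n$ variables, while the unknowns $f_+,f_-$ at the two ends are series in $n-1$ variables. We do not try to solve this overdetermined system. Instead we apply derivations of the field $\C$ to the identity $F=F'$. Since $\gamma$ is transcendental, this shows that the range of the first variation of $F$ lies in that of $F'$, up to a finite dimensional space.

By Hadamard's formula, the variation coming from one end is the diagonal part of $V^tgV$. Here $g$ is the displacement of the boundary and $V$ is essentially the operator that puts the monodromy in normal form. A dimension count (Proposition \ref{rigid}) shows that the range of this map determines $V$ up to a change of variables on the boundary and a multiplier. After a finite ambiguity is excluded, this gives the distance function between the two ends up to reparametrization, and the distance function determines the ends.

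\subsection{Applications to non-convex domains and to resonances}
If the length of the orbit is prescribed, as it is in \cite{Ze09,HZ10}, convexity is unnecessary.

\begin{coro}\label{nonconvex}
Let $\Omega,\Omega'\subset\R^n$ be isospectral bounded domains with connected analytic boundaries. Suppose that they have simple bouncing ball orbits of the same length, one of which is transcendental. Then they are congruent.
\end{coro}

Outside two strictly convex obstacles there is only one trapped ray, so the competitor needs no genericity hypothesis. The next result was obtained in \cite{Ze04} for mirror symmetric pairs in the plane.

\begin{theo}\label{obstacles}
Let $n\ge3$ be odd. Let each of $K,K'\subset\R^n$ be the union of two disjoint strictly convex analytic bodies, and let the trapped ray of $K$ be transcendental. If $K$ and $K'$ have the same Dirichlet resonances, with multiplicities, then they are congruent.
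\end{theo}

The hypothesis on $K$ is generic, by the proof of Proposition \ref{genprop}(a).

\subsection{Prospects for arbitrary competitors}
Theorem \ref{main} keeps one hypothesis on $\Omega'$, of the same kind as in \cite{Ze09,HZ10}. We have not removed it. Without it, several orbits could contribute at the same time, and their contributions can cancel to high order \cite{KV}. Our results say nothing about special domains such as ellipsoids. We also treat only the Dirichlet problem, because the proof uses that Hadamard's formula then involves a single square.

\subsection{Comparison to works of Zelditch and Hezari--Zelditch}
The articles \cite{Ze09,HZ10} compute the terms of each wave invariant that contain the highest derivatives of $f_\pm$. Their symmetry assumptions leave just as many unknowns as these terms can detect, so the Taylor coefficients can be found one degree at a time. We keep a larger family of terms, namely the operator $R_s$ of \eqref{Rs}, which contains all powers of the cubic coefficients. For $n\ge3$ even this operator has a kernel in every degree (Remark \ref{kernel}). We use only that the kernel is small.

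\subsection{Previous positive results}
Balls are determined by their spectra, by the isoperimetric inequality. Nearly circular ellipses are determined among all smooth plane domains \cite{HZ22}, and almost every ellipse is locally determined \cite{Ko}. Rigidity under symmetric deformations is proved in \cite{CdV,DKW}. For the parallel problem of a potential well, see \cite{CG} in dimension one, and \cite{GU,He,We} in higher dimensions under symmetry assumptions.

Several of our tools are taken from earlier work. The normal form and its spectral invariance are due to Guillemin \cite{Gu} and Zelditch \cite{Ze98}, and we use the monodromy formulation of \cite{SZ,IS,ISZ,CP,HZ10}. The idea that a nonzero cubic term makes odd coefficients audible appears in \cite{Ze09,CG}. We follow \cite{HZ22} in reducing the trace to the boundary by Rellich's identity. The comparison of tangent spaces at a point with algebraically independent coordinates is familiar from the rigidity theory of frameworks \cite{Co}. The transcendence of generic jets was observed by Le Gal \cite{LG}.

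\subsection{Organization of the paper}
Section \ref{s2} constructs the normal form and computes its first variation. Section \ref{s3} is purely algebraic and contains the dimension count. Theorem \ref{local} is proved in Section \ref{s4}. In Section \ref{s5} we establish the generic properties and prove the global results.

\section{The normal form and its first variation}\label{s2}

\subsection{Formal operators}
Put $d=n-1$. If $\lambda$ is the frequency, put $h=i/\lambda$, so that $e^{i\lambda S}=e^{-S/h}$. Let $\cW$ be the algebra of formal power series over $\C$ in $x_1,\dots,x_d$, $\xi_j=h\pa_{x_j}$ and $h$. We identify its elements with their Weyl symbols. The \emph{degree} is defined by $\deg x_j=\deg\xi_j=1$ and $\deg h=2$. The transpose is $b^t(x,\xi,h)=b(x,-\xi,h)$. The set
\[
\cG=\{\exp(\chi/h):\ \chi\in\cW\text{ has only terms of degree}\ge3\}
\]
is a group of series in $x,\xi,h^{\pm1}$ with finitely many terms of each degree. It acts on $\cW$ by conjugation.

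An elliptic semiclassical Fourier integral operator of order zero whose canonical transformation fixes the origin has a Taylor series there; see \cite{IS,ISZ}. This series is the product of a \emph{leading part} and an element of $\cG$. The leading part is a metaplectic operator times a scalar $ce^{-\ell/h}$. If the fixed point is nondegenerate, the trace of the microlocalized operator has a stationary phase expansion, denoted by $\Tr$. It depends only on the Taylor series and is invariant under conjugation.

We call $\chi|_{h=0}$ the \emph{Hamiltonian} of $\exp(\chi/h)$. It determines, and is determined by, the underlying formal canonical transformation. Let $\cG_0\subset\cG$ be the subgroup of elements whose Hamiltonian is odd in $\xi$. Equivalently, the canonical transformation commutes with $\iota(x,\xi)=(x,-\xi)$. For $V\in\cG_0$ the Hamiltonian of $V^tV$ vanishes, so $V^tV\in\cW$. Hence
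\begin{equation}\label{inW}
V^tgV=(V^tV)(V^{-1}gV)\in\cW\qquad\text{for all }g\in\C[[x]].
\end{equation}

\subsection{The monodromy operator}
Let $\gamma$ be a primitive periodic orbit of length $L$. Along a link with direction $e_n$, the microlocal solutions of $(\Delta+\lambda^2)u=0$ are the superpositions
\[
u(X)=\int e^{-X\cdot\omega(\eta)/h}a(\eta)\,d\eta,\qquad\omega(\eta)=\big(\eta,\sqrt{1-|\eta|^2}\big).
\]
Restriction to the boundary at either end of the link is an elliptic Fourier integral operator $J$ acting on $a$, with kernel $e^{-X(x)\cdot\omega(\eta)/h}$. The \emph{link operator} $J_{\rm end}J_{\rm start}^{-1}$ sends the boundary value at the start of the link to that at its end.

Fix one reflection of $\gamma$. The \emph{monodromy operator} $M$ at this reflection is the product of the link operators around $\gamma$, with a factor $-1$ for each reflection. The monodromy operators at different reflections are conjugate. Let $u^{\rm in}[\varphi]$ and $u^{\rm out}[\varphi]$ be the incoming and outgoing waves with boundary value $\varphi$, and put
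\[
A^{\rm in/out}\varphi=h\pa_{x_n}u^{\rm in/out}[\varphi]\big|_{x_n=f(x)},\qquad B=(1+|\nabla f|^2)(A^{\rm in}-A^{\rm out}).
\]
These are pseudodifferential operators. If $\nu$ is the inward normal, then
\[
B\varphi\,dx=h\pa_\nu(u^{\rm in}[\varphi]-u^{\rm out}[\varphi])\,dS.
\]
At normal incidence the Taylor series of $B$ has constant term $2$, so $B/2\in\cG$.

Let $\Bbbk_2$ be the algebraic closure in $\C$ of the field generated by the coordinates of the vertices and the quadratic Taylor coefficients there. We say that a series is \emph{polynomial in the data} if each of its coefficients is a polynomial over $\Bbbk_2$ in the Taylor coefficients of order $\ge3$. Expanding the explicit kernel of $J$ shows that $J$ has this property, apart from the scalar in its leading part. The property is preserved by products, inverses and logarithms in $\cG$. So the link operators, $M$ and $B$ are polynomial in the data.

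Now vary $f$ by $\delta f$ at the chosen reflection only. The two restriction operators there vary by $\delta J=h^{-1}\delta f\,A^{\rm in/out}J$. Hence $h\,\delta M=\delta f\,A^{\rm in}M-M\,\delta f\,A^{\rm out}$, that is,
\begin{equation}\label{varM}
h\,\delta M\,M^{-1}=gB+C-MCM^{-1},\qquad g=\frac{\delta f}{1+|\nabla f|^2},\quad C=\delta f\,A^{\rm out}.
\end{equation}

The next statement is the trace formula of \cite{GM} in monodromy form \cite{SZ,ISZ,HZ10}. We recall a derivation in the present notation.

\begin{prop}\label{trace}
Let $\gamma$ be nondegenerate, and let $w_r$ be the contribution of $\gamma^r$ to $w_\Omega$, cut off near $t=rL$. Then
\[
\int e^{i\lambda t}w_r(t)\,dt\sim\frac1{2ir}\,\pa_\lambda\Tr M^r,\qquad\lambda\to+\infty.
\]
The leading term is $e^{ir\lambda L}$ times a constant of modulus $\frac L2|\det(1-P_\gamma^r)|^{-1/2}$. If $\gamma$ is not self-retracing, its reverse makes a second, equal contribution.
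\end{prop}

\begin{proof}
Let $\phi_j$ be the Dirichlet eigenfunctions, with eigenvalues $\lambda_j^2$. For $t>0$ the Dirichlet-to-Neumann map of the wave equation has the symmetric kernel $\Lambda(t)=\sum\lambda_j^{-1}\sin(t\lambda_j)\,\pa_\nu\phi_j\otimes\pa_\nu\phi_j$. Rellich's identity $\int(X\cdot\nu)|\pa_\nu\phi_j|^2dS=-2\lambda_j^2$ gives
\[
2\pa_tw_\Omega(t)=\Tr\big((X\cdot\nu)\Lambda(t)\big).
\]
By geometric optics, a wave launched with boundary value $\varphi$ returns after $r$ circuits and is then equal to $u^{\rm out}[M^r\varphi]-u^{\rm in}[M^r\varphi]$. Therefore
\[
\frac2h\int e^{i\lambda t}w_r\,dt\sim-\frac1h\sum_j\Tr(g_jB_jM_j^r).
\]
The sum is over the reflections of $\gamma$, and $g_j$ is the function $g$ of \eqref{varM} for the infinitesimal dilation of $\Omega$. By \eqref{varM}, the right side is $-1/r$ times the derivative of $\Tr M^r$ under dilation. Dilating $\Omega$ is equivalent to rescaling $\lambda$, so this derivative is $\lambda\pa_\lambda\Tr M^r$. This proves the formula. The leading term is that of \cite{GM}, and the last assertion follows from the symmetry of $\Lambda(t)$.
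\end{proof}

\subsection{Self-retracing orbits}
Let $\gamma$ be self-retracing, with distinct endpoints $Q_\pm$, each visited once per period. Let $f_\pm$, $B_\pm$, $M_\pm$ be the corresponding objects. We use coordinates $(x,\xi)$ at $Q_+$ and $(y,\eta)$ at $Q_-$. Let $T_+$ propagate boundary values from $Q_-$ to $Q_+$, and let $T_-$ propagate them back. Then $M_\pm=T_\pm T_\mp$.

Green's formula gives
\begin{equation}\label{recip}
B_\pm^t=B_\pm,\qquad(B_+T_+)^t=B_-T_-,\qquad\text{and hence}\qquad M_\pm^tB_\pm=B_\pm M_\pm.
\end{equation}
For the first identity, apply it to two outgoing, or two incoming, waves with a cutoff near $Q_\pm$. Their product oscillates rapidly, so the terms containing derivatives of the cutoff are $O(\lambda^{-\infty})$. For the second, apply it to two waves that run along the path in opposite directions. Both vanish on the boundary near the intermediate vertices, so only the two ends contribute.

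Let $\mu_1^{\pm1},\dots,\mu_d^{\pm1}$ be the eigenvalues of $P_\gamma$. Assume that $\gamma$ is \emph{nonresonant}, meaning that $\mu^a\ne1$ for all $a\in\Z^d\setminus\{0\}$. We work at one end and drop the sign. By \eqref{recip} the leading part $M_0$ of $M$ is symmetric. So $\iota$ interchanges the eigenlines of $\Ad M_0$ for $\mu_j$ and $\mu_j^{-1}$ in the space of linear forms. After a complex linear change of $x$ over $\Bbbk_2$, with the dual change of $\xi$, we therefore have
\[
\Ad M_0\,(x_j\mp\xi_j)=\mu_j^{\pm1}(x_j\mp\xi_j).
\]
We call these \emph{normal coordinates}. They remain normal under the \emph{sign changes} $\ep\in\{\pm1\}^d$, which act by $(x_j,\xi_j)\mapsto(\ep_jx_j,\ep_j\xi_j)$. Put
\[
I_j=x_j^2-\xi_j^2,\qquad\cY=\C[[I_1,\dots,I_d,h]]\subset\cW.
\]
The symbol $(x-\xi)^a(x+\xi)^bh^c$ is an eigenvector of $\Ad M_0$ with eigenvalue $\mu^{a-b}$. Let $\Av:\cW\to\cY$ be the projection that keeps the terms with $a=b$. In view of \eqref{inW}, every $V\in\cG_0$ defines a linear map
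\begin{equation}\label{RV}
\cR_V:\C[[x]]\to\cY,\qquad\cR_Vg=\Av(V^tgV).
\end{equation}

\begin{prop}\label{nf}
There are $F\in\cY$ and $V_\pm\in\cG_0$, polynomial in the data, with the following properties.
\begin{enumerate}
\item[(a)] At either end, $M$ is conjugate under $\cG$ to $M_0\exp(F/h)$.
\item[(b)] If $\delta f_\pm$ vanish to third order and $g_\pm=\delta f_\pm/(1+|\nabla f_\pm|^2)$, then
\[
\delta F=2\cR_{V_+}g_++2\cR_{V_-}g_-.
\]
\item[(c)] Let $\kappa$ and $u_\pm$ be the canonical transformations of $T_+$ and $V_\pm$. Then $\kappa=u_+\circ\tau\circ u_-^{-1}$, where $\tau$ has the form
\[
x_j\mp\xi_j=t_j(I)^{\pm1}(y_j\mp\eta_j).
\]
The series $t_j(I)^2$ depend only on $\mu$ and $F$, and $t_j(0)^2\in\{\mu_j,\mu_j^{-1}\}$.
\end{enumerate}
The terms of degree $<m$ of $u_\pm$ and $\tau$ involve only Taylor coefficients of order $\le m$.
\end{prop}

\begin{proof}
Conjugating $M_0\exp(\chi/h)$ by $\exp(\psi/h)$, with $\psi$ homogeneous of degree $m$, changes $\chi$ by $(\Ad M_0^{-1}-1)\psi$ plus terms of higher degree. By nonresonance we can remove the terms in $\ker\Av$ one degree at a time. This gives $U\in\cG$ and $F\in\cY$, polynomial in the data, with
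\[
U^{-1}MU=N:=M_0\exp(F/h).
\]
The same computation shows that an element of $\cG$ which conjugates one such normal form to another has the form $\exp(G/h)$ with $G\in\cY$. In particular $F$ is unique. Since $T_+$ conjugates $M_-$ to $M_+$, the series $F$ is the same at both ends, and $U_+^{-1}T_+U_-$ is its leading part times some $\exp(G/h)$ with $G\in\cY$.

We have $N^t=N$. So by \eqref{recip}, $\frac12U^tBU$ commutes with $N$, and it equals $\exp(G/h)$ for some $G\in\cY$. Replacing $U$ by $U\exp(-G/2h)$, we get $U^tBU=2$. Put $V=\frac12BU$. Then $V^t=U^{-1}$, while $V$ and $U$ have the same Hamiltonian. Hence $V\in\cG_0$.

For (b), note that $M_0$ does not vary. With $Y=U^{-1}\delta U$ we have
\[
U^{-1}(\delta M\,M^{-1})U=h^{-1}\delta F+Y-NYN^{-1}.
\]
Multiply by $h$, insert \eqref{varM} and apply $\Av$. Since $\Av\circ\Ad N=\Av$, we obtain
\[
\delta F=\Av(U^{-1}gBU)=2\Av(V^tgV).
\]
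Now add the contributions of the two ends. Each coefficient of this identity is linear in finitely many coefficients of $\delta f_\pm$, so it holds for complex formal variations as well.

For (c), the form of $\tau$ was found in the first paragraph. The canonical transformation of $T_-$ is $\iota\kappa^{-1}\iota=u_-(\iota\tau^{-1}\iota)u_+^{-1}$, and $\iota\tau^{-1}\iota$ is given by the formula for $\tau$ with the two ends interchanged. So the canonical transformation of $N$ multiplies $x_j-\xi_j$ by $t_j(I)^2$. The final assertion holds because the construction proceeds degree by degree.
\end{proof}

\subsection{The normal form as a spectral invariant}
The following is the argument of \cite{Gu,Ze98,ISZ}.

\begin{lemm}\label{sameF}
Let $\gamma$ be as above and nonresonant, and let $\gamma'$ be a nondegenerate bouncing ball orbit of another domain. Suppose that $\gamma^r$ and $\gamma'^{\,r}$ contribute the same singularity for all $r$. Then $L=L'$, the maps $P_\gamma$ and $P_{\gamma'}$ have the same eigenvalues, and, when these are labelled in the same way, $F=F'$.
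\end{lemm}

\begin{proof}
By Proposition \ref{trace}, $L=L'$ and $\Tr M^r=\Tr M'^{\,r}$ for all $r$. The leading terms give
\[
\prod_j\big(\mu_j^{2r}-4\mu_j^r+6-4\mu_j^{-r}+\mu_j^{-2r}\big)=\text{the same product for }\mu'.
\]
The sequences $r\mapsto z^r$, $z\in\C^*$, are linearly independent. So each $\mu_j$ lies in the group generated by $\mu'_1,\dots,\mu'_d$. This group thus has rank $d$, and $\gamma'$ is nonresonant. On either side, the eigenvalues are now exactly the numbers $z$ for which $z^r$ has coefficient $-4\cdot6^{d-1}$.

Write $F=\widehat F(I,h)$ as a series in the commuting \emph{operators} $I_j$. In the Hermite basis, $I_j$ has eigenvalues $h(2a_j+1)$ and $M_0$ has eigenvalues proportional to $\mu^a$. This gives
\[
\frac{\Tr M^r}{\Tr M_0^r}=\frac{\exp\big(r\widehat F(2h\pa_z,h)/h\big)Z(z)}{Z(z)}\bigg|_{e^{z_j}=\mu_j^r},\qquad Z(z)=\prod_j\frac1{\sinh(z_j/2)}.
\]
Each coefficient on both sides is rational in $\mu$, so the identity holds whether or not the sum over $a$ converges.

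Suppose that $\widehat F-\widehat F'$ has lowest homogeneous part $H\ne0$. Then $Z^{-1}H(2\pa_z,1)Z$ vanishes at $e^z=\mu^r$ for all $r$. It is a nonzero polynomial in the $\coth(z_j/2)$, because $Z^{-1}\pa_z^aZ$ has top term a nonzero multiple of $\prod\coth^{a_j}(z_j/2)$. But by nonresonance no nonzero polynomial vanishes at all the points $\mu^r$. This is a contradiction.
\end{proof}

\section{The range of the first variation determines the normalizing operator}\label{s3}

\subsection{Weights}
Besides the degree we use a second grading, the \emph{weight}:
\[
\operatorname{wt}x_j=2,\qquad\operatorname{wt}\xi_j=1,\qquad\operatorname{wt}h=3.
\]
It respects the relation $[\xi_j,x_j]=h$. On the target space $\cY$ we put $\operatorname{wt}I_j=4$ and $\operatorname{wt}h=3$. If the symbol $x^a\xi^bh^c$ has weight $w$, its average is zero or has weight $w+|b|$. Consequently:

\smallskip
\noindent$(*)$ \emph{If all terms of $b\in\cW$ have weight $\ge w$, then so do all terms of $\Av b$. The part of $\Av b$ of weight $w$ is $\Av(b_w|_{\xi=0})$, where $b_w$ is the part of $b$ of weight $w$.}
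\smallskip

Let $V=\exp(\chi/h)\in\cG_0$. The Hamiltonian is odd in $\xi$, so all terms of $\chi/h$ have positive weight, except for a term $\sigma(\xi)/h$ with $\sigma$ a cubic form. Thus $V=e^{\sigma(\xi)/h}+(\text{positive weight})$. We call $s=-\sigma/4$ the \emph{cubic form of $V$}.

The operator $a(\xi)\,e^{k\cdot x}\,b(\xi)$ has Weyl symbol $a(\xi+\frac h2k)\,b(\xi-\frac h2k)\,e^{k\cdot x}$. Expanding in $k$, we find for every polynomial $g$ that
\begin{equation}\label{sandwich}
\big(a(\xi)\,g(x)\,b(\xi)\big)\big|_{\xi=0}=a(\tfrac h2\pa)\,b(-\tfrac h2\pa)\,g.
\end{equation}
Let $g$ be homogeneous of degree $m$. By $(*)$ and \eqref{sandwich}, all terms of $\cR_Vg$ have weight $\ge2m$, and the part of weight $2m$ is
\begin{equation}\label{Rs}
R_sg:=\Av\big(e^{h^2s(\pa)}g\big).
\end{equation}
The map $\Av$ sends $x^{2a}$ to a nonzero multiple of $I^a$ and kills all other monomials in $x$. So for a polynomial $b(x,h)$,
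\begin{equation}\label{even}
\Av b=0\iff\sum_\ep b(\ep x,h)=0.
\end{equation}
Note also that $(e^{h^2s(\pa)}g)\circ\ep=e^{h^2(s\circ\ep)(\pa)}(g\circ\ep)$.

\begin{rema}\label{kernel}
If $d\ge2$ and $s$ is generic, there are $k\in\C^d$ and $\ep$ with $s(k)=s(\ep k)$ and $\ep k$ not proportional to $k$. Then $R_s$ kills $(k\cdot x)^m-(\ep k\cdot x)^m$ for every $m$.
\end{rema}

For a subspace $\cZ\subset\cY$, let $\dim_D\cZ$ be its dimension modulo terms of weight $>2D$. Let $\gr\cZ$ be the span of the lowest weight parts of its elements. Then $\dim_D\cZ$ is also the dimension of the part of $\gr\cZ$ of weight $\le2D$. Let $q(D)\sim D^d/d!$ be the dimension of the space of polynomials of degree $\le D$ in $x$. We have shown that
\begin{equation}\label{upper}
\dim_D\ran\cR_V\le q(D)\qquad\text{for every }V\in\cG_0.
\end{equation}

\subsection{Two counting lemmas}

\begin{lemm}\label{few}
A nonzero linear differential operator with polynomial coefficients on $\C^d$ has $O(D^{d-1})$ linearly independent polynomial solutions of degree $\le D$.
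\end{lemm}

\begin{proof}
Choose a hyperplane that is noncharacteristic at one of its points. A polynomial solution is determined by its Cauchy data there, and these are a fixed number of polynomials of degree $\le D$ in $d-1$ variables.
\end{proof}

\begin{lemm}\label{separate}
Fix a finite set $\Sigma$ of cubic forms and an integer $p\ge1$. There is a nonzero polynomial $\Theta$ with the following property. If $G_{s,e}(x)$ are polynomials and
\[
\sum_{s\in\Sigma}\ \sum_{0\le e<2p}h^e\exp\big(h^2s(\pa)\big)G_{s,e}=0,
\]
then $\Theta(\pa)G_{s,e}=0$ for all $s$ and $e$.
\end{lemm}

\begin{proof}
Treat even and odd $e$ separately, and put $z=h^2$. The relation becomes $\sum_s\exp(zs(\pa))G_s(x,z)=0$, where $G_s$ has degree $<p$ in $z$. The operator $(\pa_z-s'(\pa))^p$ kills the term with index $s'$. Applying these operators for all $s'\ne s$ gives
\[
\prod_{s'\ne s}\big(\pa_z+s(\pa)-s'(\pa)\big)^pG_s=0.
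\]
Thus $\Theta_s(\pa)G_s=\pa_zH\,G_s$, where $\Theta_s=\prod_{s'\ne s}(s-s')^p$ and $H$ has constant coefficients. Iterating, $\Theta_s(\pa)^pG_s=H^p\pa_z^pG_s=0$. Take $\Theta=\prod_s\Theta_s^p$.
\end{proof}

\subsection{The rigidity statement}
Let $\cP\subset\cG_0$ be the group of operators $\Pi\varphi=w\cdot(\varphi\circ\vartheta)$, where $w\in\C[[x]]$, $w(0)=1$, and $\vartheta$ is a formal diffeomorphism tangent to the identity. The operator $\Pi^tg\Pi$ is multiplication by $(w^2g/\det d\vartheta)\circ\vartheta^{-1}$. Hence $\cR_{\Pi V}$ and $\cR_V$ have the same range. Conjugating $V$ by a sign change $\ep$ also preserves the range, and replaces $s$ by $s\circ\ep$. The next proposition is a converse.

\begin{prop}\label{rigid}
Let $V_\pm,V'_\pm\in\cG_0$, and let $s_\pm$ be the cubic forms of $V_\pm$. Assume that the $2^{d+1}$ forms $s_\pm\circ\ep$ are distinct. Assume also that, for some finite dimensional $\mathcal E\subset\cY$,
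\[
\ran\cR_{V_+}+\ran\cR_{V_-}\ \subset\ \cZ:=\ran\cR_{V'_+}+\ran\cR_{V'_-}+\mathcal E.
\]
Then, after conjugating $V'_+$ and $V'_-$ by sign changes and possibly interchanging them, we have $V'_\pm\in\cP V_\pm$.
\end{prop}

\begin{proof}
By \eqref{upper},
\begin{equation}\label{budget}
\dim_D\cZ\le2q(D)+O(1).
\end{equation}
Below, $g_+$, $g_-$ and $g$ are polynomials of degree $\le D$. Let $V$ be either of $V'_\pm$, and let $s$ be its cubic form.

\emph{Step 1: $s$ is one of the forms $s_\pm\circ\ep$.} Suppose not. Let $g$ be even in each variable, and consider
\[
(g_+,g_-,g)\longmapsto R_{s_+}g_++R_{s_-}g_-+R_sg\ \in\gr\cZ.
\]
On the kernel of this map, \eqref{even} gives a relation as in Lemma \ref{separate}. The polynomials attached to $s_+$, $s_-$ and $s$ are $g_+$, $g_-$ and a positive multiple of $g$. By Lemmas \ref{separate} and \ref{few}, the kernel has dimension $O(D^{d-1})$. The rank is therefore $(2+2^{-d})q(D)+O(D^{d-1})$, contrary to \eqref{budget}.

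After a sign change we may assume, say, that $s=s_+$.

\emph{Step 2: $V\in\cP V_+$.} If $V\ne V_+$, then $VV_+^{-1}=1+v+(\text{higher weight})$, where $v\ne0$ is homogeneous of some weight $j>0$. It is the lowest weight part of $\log(VV_+^{-1})$. Write it with the multiplications to the left of the derivatives:
\[
v=\sum v_{abc}\,x^a\xi^bh^c.
\]
The sum is finite, $c\ge-1$, and $|b|$ is odd if $c=-1$. So $|b|+c\ge0$ in every term.

The terms with $|b|+c=0$ are functions of $x$ and vector fields. If $v$ has only such terms, then $\exp v\in\cP$. In that case we replace $V$ by $\exp(-v)V$, which preserves the range and increases $j$. If this can be repeated until $V=V_+$, or indefinitely, then the product of the corrections converges in $\cP$, and Step 2 is proved.

Otherwise we reach a $V$ for which $v$ has a term with $|b|+c\ge1$. Let $g$ be homogeneous of degree $m$. Then all terms of $V^tgV-V_+^tgV_+$ have weight $\ge2m+j$, and the part of that weight is $e^{-\sigma/h}(v^tg+gv)e^{\sigma/h}$ with $\sigma=-4s_+$. By $(*)$ and \eqref{sandwich}, the element $\cR_Vg-\cR_{V_+}g$ of $\cZ$ begins in weight $2m+j$ with
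\[
Eg:=\sum_{e\ge0}h^eR_{s_+}(D_eg),\qquad D_eg=2\sum_{|b|+c=e}v_{abc}\,(-\tfrac12\pa)^b(x^ag).
\]
The operators $\pa^b\circ x^a$ are linearly independent, so $D_{e_0}\ne0$ for some $e_0\ge1$. Now consider
\[
(g_+,g_-,g)\longmapsto R_{s_+}g_++R_{s_-}g_-+Eg.
\]
Its values lie in $\gr\cZ$ and have weight $\le2D+j$. On its kernel, \eqref{even} and Lemma \ref{separate} give
\[
\Theta(\pa)D_{e_0}g=0,\qquad\Theta(\pa)(g_++D_0g)=0,\qquad\Theta(\pa)g_-=0.
\]
By Lemma \ref{few} the kernel has dimension $O(D^{d-1})$. Hence $\dim_{D+j}\cZ\ge3q(D)-O(D^{d-1})$, again contrary to \eqref{budget}.

\emph{Step 3: $V'_+$ and $V'_-$ correspond to different ends.} Otherwise $\cR_{V'_+}$ and $\cR_{V'_-}$ have the same range, and $\dim_D\cZ\le q(D)+O(1)$. But the count of Step 1 with $g=0$ gives $\dim_D\cZ\ge2q(D)-O(D^{d-1})$.
\end{proof}

\section{Transcendental orbits: Proof of Theorem \ref{local}}\label{s4}

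\subsection{First consequences of transcendence}

\begin{lemm}\label{basic}
Let $\gamma$ be a transcendental orbit.
\begin{enumerate}
\item[(a)] Either $\gamma$ is a closed polygon with distinct vertices, or it retraces a path with distinct vertices.
\item[(b)] $\gamma$ is nondegenerate.
\item[(c)] If $\gamma$ is self-retracing, then no two vertices of the path are conjugate along it, and $\gamma$ is nonresonant.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) At each visit to a vertex, the normal bisects the directions to the two neighbouring vertices. If two visits had different sets of neighbours, the equality of the two bisectors would be a nontrivial algebraic relation among the vertices. So each vertex has a fixed set of one or two neighbours, which gives (a).

(b) The Hessian of the length function at $\gamma^r$ is $H_0-2\bigoplus_j\cos\theta_j\,f_j''(0)$. Here $H_0$ and the angles of incidence $\theta_j<\pi/2$ depend algebraically on the vertices alone. The determinant is a polynomial in the matrices $f_j''(0)$, and it is nonzero when they are large multiples of the identity. By transcendence it is nonzero for $\gamma$. So $\gamma^r$ has no periodic Jacobi field.

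(c) The same argument, applied to the vertices strictly between two given ones, shows that these two are not conjugate. In particular the length $S(x,y)$ of the broken ray joining points near $Q_+$ and $Q_-$ is smooth and generates $\kappa$. Its quadratic part is $\frac12H_+x\cdot x-Cx\cdot y+\frac12H_-y\cdot y$. Here $C$ is invertible, and neither $C$ nor $H_\pm+f_\pm''(0)$ depends on $f_\pm$. The Jacobi equations are
\[
2H_+x_i=C^t(y_{i-1}+y_i),\qquad2H_-y_i=C(x_i+x_{i+1}).
\]
So the numbers $2+\mu_j+\mu_j^{-1}$ are the eigenvalues of $4C^{-1}H_-(C^t)^{-1}H_+$. As $H_\pm$ range over complex symmetric matrices, these eigenvalues take all values. By transcendence, $\mu_1,\dots,\mu_d$ are algebraically independent.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{local}. Primes refer to $\Omega'$. By Lemmas \ref{basic} and \ref{sameF}, Proposition \ref{nf} applies to both orbits, and
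\[
L=L',\qquad\mu=\mu',\qquad F=F'.
\]
Let $\Bbbk$ be the algebraic closure of the field generated by $\Bbbk_2$ and all Taylor coefficients at the intermediate vertices of $\gamma$. The coefficients of order $\ge3$ of $f_\pm$ are algebraically independent over $\Bbbk$.

A \emph{derivation} is an additive map $\dd:\C\to\C$ that satisfies the Leibniz rule. It acts on power series coefficient by coefficient. A derivation can be prescribed arbitrarily on a transcendence basis. So for any series $p_\pm$ vanishing to third order there is a derivation with
\begin{equation}\label{der}
\dd|_\Bbbk=0,\qquad\dd f_\pm=p_\pm.
\end{equation}
By the chain rule, $\dd$ acts on any series that is polynomial in the data of $\gamma$ as the first variation in the direction $p_\pm$.

\subsection{The classical variation}
For a sign change $\ep$ put $\kappa^\ep=u_+\circ\tau\circ\ep\circ u_-^{-1}$, so that $\kappa^1=\kappa$. On the graph of the linear part of $\tau$,
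\begin{equation}\label{graph}
y_j=c_jx_j+b_j\xi_j,\qquad x_j=c_jy_j-b_j\eta_j,
\end{equation}
where $2c_j=t_j(0)+t_j(0)^{-1}$ and $2b_j=t_j(0)-t_j(0)^{-1}$. Since $\mu_j\ne\pm1$, we have $b_jc_j\ne0$. So $(x,y)$ are coordinates on this graph, and each $\kappa^\ep$ has a generating function $S^\ep(x,y)$. We normalize it by $S^\ep(0,0)=L/2$. Then $S^1=S$.

\begin{lemm}\label{classical}
In \eqref{der}, let $p_\pm$ be homogeneous of odd degree $m\ge3$. There are homogeneous polynomials $\chi_+(x,\xi)$ and $\chi_-(y,\eta)$ of degree $m$, odd in $\xi$ and $\eta$ respectively, such that on the graph \eqref{graph}
\begin{align}
-(\dd S^\ep)(x,\ep y)&=\chi_+(x,\xi)-\chi_-(\ep y,\ep\eta)+(\text{degree}>m),\label{dSe}\\
p_+(x)+p_-(y)&=\chi_+(x,\xi)-\chi_-(y,\eta).\label{coh}
\end{align}
Equation \eqref{coh} and the parity conditions determine $\chi_\pm$ uniquely.
\end{lemm}

\begin{proof}
The variation of a canonical transformation is a Hamiltonian vector field. With a suitable sign convention, its Hamiltonian is minus the variation of the generating function, regarded as a function on the graph. The Hamiltonians of $\dd u_\pm$ begin in degree $m$ and are odd in the momenta; let $\chi_\pm$ be their parts of degree $m$. The Hamiltonian of $\dd\tau$ is a series in $I$ with no terms of degree $<m$. As $m$ is odd, it has none of degree $m$. This gives \eqref{dSe}. By the first variation of length, $-\dd S=p_+(x)+p_-(y)+(\text{degree}>m)$, which gives \eqref{coh}.

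The difference of two solutions is a function on the graph that is odd under both reflections $\xi\mapsto-\xi$ and $\eta\mapsto-\eta$. It is invariant under their product, which is the linearized Poincar\'e map. By nonresonance it is a polynomial in $I$, so it is also even, and it vanishes.
\end{proof}

\begin{lemm}\label{cubics}
The $2^{d+1}$ forms $s_\pm\circ\ep$ are distinct.
\end{lemm}

\begin{proof}
The pair $(s_+,s_-)$ is a polynomial function over $\Bbbk$ of the cubic parts of $(f_+,f_-)$. By the proof of Lemma \ref{classical} with $m=3$, its differential sends $(p_+,p_-)$ to a nonzero constant times $(\chi_+(0,\cdot),\chi_-(0,\cdot))$. Suppose this vanishes. Then $\chi_+=\sum\alpha_j(x)\xi_j$ and $\chi_-=\sum\beta_j(y)\eta_j$ with quadratic forms $\alpha_j,\beta_j$. By \eqref{graph}, the part of \eqref{coh} of bidegree $(2,1)$ in $(x,y)$ reads $\sum\alpha_j(x)y_j/b_j=0$. So $\chi_+=0$. Likewise $\chi_-=0$, and hence $p_\pm=0$.

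The differential is thus injective between spaces of equal dimension. It follows that the coefficients of $s_+$ and $s_-$ are algebraically independent over $\Bbbk$. In particular, the coefficients of the pure cubes are nonzero and have distinct squares. This proves the lemma.
\end{proof}

\subsection{Comparison of the two domains}
Let $g_\pm$ be any series vanishing to third order, and choose $\dd$ as in \eqref{der} with $p_\pm=(1+|\nabla f_\pm|^2)g_\pm$. By Proposition \ref{nf}(b),
\[
\dd F=2\cR_{V_+}g_++2\cR_{V_-}g_-.
\]
The coefficients of $F'$ are polynomials over $\Bbbk_2'$ in the higher Taylor coefficients of $f'_\pm$. So the chain rule and Proposition \ref{nf}(b) give
\[
\dd F'=2\cR_{V'_+}g'_++2\cR_{V'_-}g'_-+F'_\dd
\]
for some series $g'_\pm$. Here $F'_\dd$ is obtained by applying $\dd$ to the coefficients of these polynomials. It depends linearly on the restriction of $\dd$ to $\Bbbk'_2$. This field has finite transcendence degree, so $F'_\dd$ lies in a finite dimensional space that does not depend on $\dd$. Let $\mathcal E$ be the sum of this space and the images under $\cR_{V_\pm}$ of the polynomials of degree $\le2$.

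Since $F=F'$, the inclusion in Proposition \ref{rigid} holds. Its other hypothesis is Lemma \ref{cubics}. After relabelling the ends of $\gamma'$ and changing the signs of its normal coordinates, we conclude that $V'_\pm\in\cP V_\pm$. Hence $u'_\pm=\pi_\pm\circ u_\pm$, where $\pi_\pm$ are cotangent lifts of formal diffeomorphisms. By Proposition \ref{nf}(c), $t'_j(I)=\ep_jt_j(I)$ for some signs $\ep_j$. Therefore
\[
\kappa'=\pi_+\circ\kappa^\ep\circ\pi_-^{-1}.
\]
The map $\kappa'$ is generated by the Euclidean distance. So there are formal complex parametrizations $X'(x)$ and $Y'(y)$ of $\pa\Omega'$ at $Q'_+$ and $Q'_-$ such that
\begin{equation}\label{dist}
S^\ep(x,y)^2=\big(X'(x)-Y'(y)\big)\cdot\big(X'(x)-Y'(y)\big).
\end{equation}

\subsection{Excluding the signs and the intermediate vertices}

\begin{lemm}\label{rank}
There is an integer $K$ such that, for every derivation $\dd$, the lowest homogeneous part of $\dd S^\ep$ contains no monomial $x^ay^b$ with $|a|>K$ and $|b|>K$.
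\end{lemm}

\begin{proof}
By \eqref{dist}, $(S^\ep)^2$ is a finite sum $\sum\alpha_i(x)\beta_i(y)$. Thus
\[
2S^\ep\,\dd S^\ep=\sum(\dd\alpha_i)\beta_i+\alpha_i(\dd\beta_i).
\]
Choose $K$ so that each element of the span of the $\alpha_i$, and each element of the span of the $\beta_i$, is determined by its terms of degree $\le K$. For $|a|>K$ there is then a functional $\ell_a$ that kills all $\alpha_i$ and equals the coefficient of $x^a$ minus a combination of coefficients of degree $\le K$. Define $\ell'_b$ in the same way for the $\beta_i$. The functional $\ell_a\otimes\ell'_b$ kills $S^\ep\dd S^\ep$. If $\dd S^\ep$ begins in degree $|a|+|b|$, its value on $S^\ep\dd S^\ep$ is $L/2$ times the coefficient of $x^ay^b$ in $\dd S^\ep$.
\end{proof}

\begin{lemm}\label{signs}
All $\ep_j$ equal $1$, and $\gamma$ is a bouncing ball orbit.
\end{lemm}

\begin{proof}
Suppose that $\ep_j=-1$. Apply Lemma \ref{classical} with $p_+=x_j^m$ and $p_-=0$, where $m>3K+2$ is odd. By uniqueness, $\chi_\pm$ involve only the $j$-th pair of variables, since setting the others to zero gives another solution. We drop the index $j$ and regard $\chi_\pm$ as polynomials in the two scalars $x,y$. By \eqref{graph}, their parity conditions are
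\[
\chi_+(x,2cx-y)=-\chi_+(x,y),\qquad\chi_-(2cy-x,y)=-\chi_-(x,y).
\]
We have $\chi_+-\chi_-=x^m$. By \eqref{dSe}, $-(\dd S^\ep)(x,-y)$ begins with $\chi_++\chi_-$. So by Lemma \ref{rank}, neither $\chi_+$ nor $\chi_-$ contains a monomial in which both exponents exceed $K$.

It follows that $\pa_y^{K+1}\chi_+(1,y)$ vanishes to order at least $m-2K-1$ at $y=0$. By parity it vanishes to the same order at $y=2c\ne0$. Its degree is at most $m-K-1<2(m-2K-1)$, so it is zero. Thus $\chi_+$ has degree $\le K$ in $y$. In the same way $\chi_-$ has degree $\le K$ in $x$. Since $m>2K$, the equation $\chi_+-x^m=\chi_-$ forces $\chi_+=x^m$. This contradicts the parity of $\chi_+$. Hence $S^\ep=S$.

Now suppose that the path has an intermediate vertex, with graph function $f(z)$ and angle of incidence $\theta$. The broken ray from $x$ to $y$ is reflected there at $z=C_1x+C_2y+\cdots$, and $C_1,C_2$ are invertible by Lemma \ref{basic}(c). By transcendence there is a derivation with $\dd f=z_1^m$ that kills $\Bbbk_2$ and the Taylor coefficients at all other vertices. By the first variation of length, $\dd S$ begins with
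\[
-2\cos\theta\,\big((C_1x)_1+(C_2y)_1\big)^m.
\]
For $m\ge2K+3$ this contradicts Lemma \ref{rank}.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{local}}
Let $X(x)$ and $Y(y)$ parametrize $\pa\Omega$ at $Q_+$ and $Q_-$. By Lemma \ref{signs} and \eqref{dist},
\begin{equation}\label{final}
(X-Y)\cdot(X-Y)=(X'-Y')\cdot(X'-Y').
\end{equation}
Put $\widetilde X=X-Q_+$, $\widetilde Y=Y-Q_-$ and $v=Q_+-Q_-$, and define the primed versions similarly. The terms of \eqref{final} that involve both $x$ and $y$ give $\widetilde X\cdot\widetilde Y=\widetilde X'\cdot\widetilde Y'$. The $n$ components of $\widetilde X$ are linearly independent, and so are those of $\widetilde Y$. Both sides therefore have rank $n$, and there is $A\in GL(n,\C)$ with
\[
\widetilde X'=A\widetilde X,\qquad\widetilde Y'=(A^t)^{-1}\widetilde Y.
\]
Setting $y=0$ in \eqref{final}, we get
\[
(\widetilde X+v)\cdot(\widetilde X+v)=(A\widetilde X+v')\cdot(A\widetilde X+v').
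\]
The graph of $f_+$ satisfies no nontrivial polynomial equation, because the coefficients of an algebraic power series generate a field of finite transcendence degree. So the last identity holds for all $\widetilde X\in\C^n$. Hence $A^tA=1$ and $Av=v'$.

It remains to see that $A$ is real. Both boundaries are real, so $\overline A$ also maps the formal germ at $Q_+$ to that at $Q'_+$. Then $A^{-1}\overline A$ is complex orthogonal, fixes $v$ and preserves $f_+$. By transcendence the principal curvatures at $Q_+$ are distinct, so $A^{-1}\overline A$ is diagonal in the principal axes, with entries $\pm1$. The cubic coefficients of $f_+$ in these axes are nonzero, so all entries equal $1$. Thus $A\in O(n,\R)$, and $Z\mapsto Q'_++A(Z-Q_+)$ is the required rigid motion.\qed

\section{Proof of the main theorem}\label{s5}

\subsection{Generic analytic domains}
In the $C^\infty$ topology, properties like (b) and (c) below are in \cite{PS,St}. We need them in $\cU$.

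\begin{prop}\label{genprop}
Every $\Omega\in\cU$ outside a negligible set has the following properties.
\begin{enumerate}
\item[(a)] For any finite family of periodic orbits, the coordinates of their distinct vertices and the Taylor coefficients of order $\ge2$ at these points are algebraically independent over $\Q$.
\item[(b)] The closed geodesics of $\pa\Omega$ and all their iterates are nondegenerate.
\item[(c)] The length of a closed geodesic of $\pa\Omega$ is never a rational multiple of the length of a periodic orbit.
\end{enumerate}
\end{prop}

\begin{proof}
We use the transversality theorem in the following form. Let $Y$ be a finite dimensional manifold, and let $\Psi$ be a smooth map from an open subset of $\cU\times Y$ to a finite dimensional manifold, transversal to a submanifold. Then $\Psi(\rho,\cdot)$ is transversal to it for all $\rho$ outside a negligible set. Indeed, near any point, transversality already holds with $\rho$ varying along a finite dimensional space of polynomials, and Sard's theorem applies on each translate of this space. Countably many closed product neighbourhoods, with compact second factor, cover the domain of $\Psi$.

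(a) The $k$-jets of graphs over a coordinate hyperplane form an affine space of dimension $d+q(k)$. Consider the map that sends $\rho$ and $p$ distinct points of $S^{n-1}$ to the $k$-jets of $\pa\Omega$ at the corresponding boundary points. It is a submersion, because polynomials interpolate arbitrary jets. So generically these $p$-tuples of jets avoid each of the countably many algebraic sets over $\Q$ of codimension $>pd$. In other words, the $k$-jets at any $p$ distinct boundary points generate a field of transcendence degree at least $p\,q(k)$.

Take the points to be all the vertices of the family. Their normals are algebraic over their coordinates. So this field is algebraic over the one generated by the $pn$ coordinates and the $p(q(k)-1-d)$ Taylor coefficients of orders $2,\dots,k$. These are $p\,q(k)$ numbers in all, so they are algebraically independent.

(b) This is vacuous for $n=2$. Let $n\ge3$, and let $c$ be a primitive closed geodesic, with normal curvature $k_c>0$. An outward normal displacement $g$ changes the induced metric, to first order, by $2g$ times the second fundamental form. Let $g$ be supported near a short arc that $c$ traverses only once.

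If $g$ vanishes on $c$, it adds a forcing term $\pm k_c\nabla g$ to the Jacobi equation, and this term is arbitrary on the arc. So the value of the return map depends submersively on $g$. The derivative is continuous in $g\in C^\infty$, so polynomial variations of $\rho$ suffice. By transversality, $1$ is generically not an eigenvalue of the linearized return map of any primitive closed geodesic. Such geodesics depend smoothly on $\rho$ and form countably many local branches.

Suppose an iterate of such a geodesic is degenerate. Take $g=\frac12\psi\operatorname{dist}(\cdot,c)^2$, with $\psi\ge0$ a bump function near the arc. Then $c$ does not move, and the index form of the iterate varies by $\int k_c\psi|J|^2$. This form is positive definite on the periodic Jacobi fields $J$. It remains so for a polynomial variation of $\rho$ close to $g$, and at all nearby degenerate points of the branch. So the degenerate parameters are locally isolated on each line in that polynomial direction, and they form a negligible set.

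(c) By (a), (b) and Lemma \ref{basic}, it suffices to compare two nondegenerate branches. Both lengths are smooth in $\rho$. A displacement $g\ge0$ supported near a point of the geodesic, away from the vertices of the orbit, changes one length to first order and leaves the other fixed. So each rational relation between them defines a smooth hypersurface, which is negligible.
\end{proof}

We also need the following known facts; see \cite[Chapters 5 and 7]{PS} and \cite{St}.
\begin{enumerate}
\item[(P1)] For a bounded smooth domain, the positive singular times of $w_\Omega$ lie in the length spectrum.
\item[(P2)] If $\Omega$ is strictly convex, its closed trajectories are the periodic orbits and the closed geodesics of $\pa\Omega$. Any sequence of them with bounded length has a subsequence that converges, together with its lengths, to a closed trajectory.
\item[(P3)] If $\Omega$ is strictly convex and a closed geodesic of $\pa\Omega$ has nondegenerate iterates, then its length is a limit of lengths of periodic orbits. This is due to Magnuson, and is classical for $n=2$.
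\end{enumerate}

\subsection{Proof of Theorem \ref{main}}
Let $\Omega$ be as in Proposition \ref{genprop}. Every primitive periodic orbit is transcendental, hence nondegenerate. The proof of Lemma \ref{basic}(a), applied to two orbits together, shows that geometrically distinct primitive orbits share no vertex. So their lengths are algebraically independent. By (c) and (P2), every primitive periodic orbit is simple. In particular, a diameter of $\Omega$ is a simple bouncing ball orbit. By Proposition \ref{trace}, $w_\Omega$ is singular at the length of every periodic orbit.

Let $\Omega'$ be isospectral to $\Omega$, with a simple bouncing ball orbit $\gamma'$ of length $L'$. Then $L'$ is an isolated singularity of $w_{\Omega'}=w_\Omega$. By (b), (c) and (P3), the lengths of the closed geodesics of $\pa\Omega$ are accumulation points of singularities. So (P1) and (P2) give $L'=r_0L$, where $L$ is the length of a primitive periodic orbit $\gamma$ of $\Omega$. The trace is singular at $L$, so $\Omega'$ has a closed trajectory of length $L$. Its $r_0$-th iterate has length $L'$ and must be $\gamma'$. Hence $r_0=1$.

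We claim that $\gamma$ is self-retracing. If not, it contributes twice, and Proposition \ref{trace} gives
\[
\det(1-P_\gamma^r)^2=16\det(1-P_{\gamma'}^r)^2\qquad\text{for all }r\ge1.
\]
The sequences $r\mapsto z^r$ are linearly independent, so this is an identity in the group ring $\Z[\C^*]$. Its left side is $\prod(1-[z])^2$, the product being over the eigenvalues $z$ of $P_\gamma$. Reduce modulo $2$. The right side vanishes. The left side does not, because $1-[z]$ is not a zero divisor when $z$ has infinite order. This proves the claim.

Theorem \ref{local} now applies. After a rigid motion, the two boundaries have the same Taylor series at $Q_+$, and the domains lie on the same side. By analyticity, $\pa\Omega$ is a component of $\pa\Omega'$. As $\Omega'$ is connected, $\Omega'\subset\Omega$. The volumes are equal by Weyl's law, so $\Omega'=\Omega$.\qed

\subsection{Proofs of the applications}
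In Corollary \ref{nonconvex}, the singularities at $rL$ come from the iterates of the two given orbits alone. Theorem \ref{local} and analytic continuation give the result.

In Theorem \ref{obstacles}, the resonances determine the regularized wave trace for $t>0$, by the Poisson formula of \cite{BGR,Me}. The segment realizing the distance between the two bodies is the only trapped ray. It is hyperbolic, hence nondegenerate. The positive singularities of the trace are the local contributions of its iterates \cite{BGR}. By Theorem \ref{local}, a rigid motion matches the Taylor series of $\pa K$ and $\pa K'$ at both ends of the segment. By analyticity it maps each component of $K$ onto a component of $K'$.\qed

\end{document}
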